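\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vt}{\vartheta}

\title{A classification of polynomially integrable geodesic flows\\ near the round projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k$, we classify the real-analytic, centrally symmetric metrics near the round metric of $S^2$ whose geodesic flow has a first integral of degree $k$ in the momenta, close to a generic integral of the round flow. Such a system is determined by one action variable, viewed as a function of the integral, and by finitely many constants. The action can be prescribed freely. In particular, a generic even polynomial is the first variation of a family of integrable metrics. The ellipsoid and the dual Moser system belong to the case $k=2$. The proof reduces the nonlinear equations to a linear matching problem on the complexified unit tangent bundle.
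\end{abstract}

\noindent\textbf{Keywords:} Classical integrability, Killing tensors, action variables, Funk transform, holomorphic discs.

\tableofcontents

\section{Introduction}

The geodesic flow of the ellipsoid and the dual Moser system of Duval and Valent \cite{DV} are centrally symmetric deformations of the round geodesic flow that remain integrable, with first integrals quadratic in the momenta. The article \cite{DV} ends by asking for generalizations of these two systems. On the $2$-sphere, we will describe all their analytic neighbours, with a generic first integral of any degree.

Classifying the metrics on closed surfaces that have a polynomial first integral is a long-standing problem; see \cite[Problem 3.1]{BMMT}. Two kinds of results are available on the sphere.
\begin{itemize}
\item In degrees $1$ and $2$ there is a complete classification \cite{Kol,BMF}.
\item In higher degree there are families of examples. Those of degrees $3$ and $4$ come from the rigid body \cite{BKF} and its generalizations \cite{Sel,DM,Val}. Kiyohara \cite{Kiy} found smooth Zoll metrics with integrals of any degree. Zoll metrics of revolution with a cubic integral are studied in \cite{MS,DMPS}.
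\end{itemize}
Locally on the surface, the problem is a quasilinear system of hydrodynamic type \cite{BM,PT}. To our knowledge, its global solutions on the sphere have not been classified in any degree $k\geq3$, even near a single solution.

Our method owes much to the holomorphic discs of LeBrun and Mason \cite{LM}, and to the transport twistor space of Bohr and Paternain \cite{BP}. What we add is the following observation. Once the first integral is fixed, the conditions on the Liouville form are linear, and the metric can be recovered afterwards from the discs.

\subsection{Prolegomena}

Let $g_0$ be the round metric of $S^2\subset\bbR^3$. Its polynomial first integrals are the polynomials in the angular momentum $\xi=x\times p$. We denote by $\cP_k$ the space of real homogeneous polynomials of degree $k\geq1$ in $\xi$, and by $\cQ=\{\xi\in\bbC^3\,|\,\xi\cdot\xi=1\}$ the complex sphere.

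\begin{defi}\label{generic}
We call $P\in\cP_k$ \emph{generic} if
\begin{enumerate}
\item[(G1)] the curve $P=0$ meets the conic $\xi\cdot\xi=0$ transversally in $\bbC P^2$;
\item[(G2)] all critical points of $P|_\cQ$ are nondegenerate.
\end{enumerate}
\end{defi}
Both conditions hold outside a proper algebraic subset of $\cP_k$. For (G2) this is the Bertini--Sard theorem, since the differentials of the elements of $\cP_k$ span every cotangent space of $\cQ$.

An \emph{integrable pair} $(g,F)$ of degree $k$ consists of a real-analytic metric $g$ on $\bbR P^2$ and a real-analytic first integral $F$ of its geodesic flow, homogeneous and polynomial of degree $k$ in the momenta. We always lift both to $S^2$. Two pairs are \emph{isometric} if an isometry of the metrics carries one integral to the other. A pair is \emph{close} to $(g_0,P)$ if its coefficients extend holomorphically to a prescribed complex neighbourhood of $S^2$, and are uniformly close there to those of $(g_0,P)$.

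In the unit cotangent bundle of $g_0$, each level set of $P$ is a union of lifted great circles, of action $\oint p\,dx=2\pi$. We say that a nearby pair $(g,F)$ has \emph{action function} $\Phi$ if a diffeomorphism close to the identity takes the lifted great circles to unit loops contained in the level sets of $F$, in such a way that
\begin{equation}\label{action}
\oint p\,dx=2\pi\big(1+\Phi(t)\big)\qquad\text{on the level }F=t.
\end{equation}
On a regular level, (\ref{action}) is one of the two action variables of the Liouville torus. An analytic action function is therefore determined by the pair.

Finally, the Funk transform $\cR f(\xi)$ is the mean of $f$ over the great circle orthogonal to $\xi$. It multiplies the spherical harmonics of each even degree by a nonzero constant; see \cite{Gui}.

\subsection{Main results}

Fix a generic $P\in\cP_k$, and put $I=P(S^2)\subset\bbR$. A function $\Phi$, holomorphic near $I$, is \emph{admissible} if it is real on the real axis and, when $k$ is odd, even.

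\begin{thm}\label{main}
(i) Let $\cU$ be a complex neighbourhood of $I$. To every sufficiently small $q\in\cP_k$, and every admissible $\Phi$ which is sufficiently small on $\cU$, there corresponds an integrable pair $(g_{q,\Phi},F_{q,\Phi})$ of degree $k$ with action function $\Phi$. It tends to $(g_0,P)$ as $(q,\Phi)$ tends to $0$.

(ii) Conversely, for every complex neighbourhood of $S^2$ there is a $\cU$ with the following property. Every integrable pair of degree $k$ which is sufficiently close to $(g_0,P)$ on that neighbourhood is isometric to one of the pairs $(g_{q,\Phi},F_{q,\Phi})$.
\end{thm}

So the action function is arbitrary, and it determines the system up to at most $(k+1)(k+2)/2$ constants. Part (i) is proved in Section \ref{Construction}, and part (ii) in Section \ref{Completeness}.

\begin{thm}\label{first}
For any $q\in\cP_k$ and any admissible $\Phi$, the pair $(g_{\varepsilon q,\varepsilon\Phi},F_{\varepsilon q,\varepsilon\Phi})$ depends analytically on the small parameter $\varepsilon$. After a change of coordinates,
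\[
g_{\varepsilon q,\varepsilon\Phi}=(1+2\varepsilon f)\,g_0+O(\varepsilon^2),
\]
where $f$ is the even function with $\cR f=\Phi(P)$. Conversely, the conformal factor $f$ of every analytic solution of the linearized equations at $(g_0,P)$ is of this form.
\end{thm}

That $\cR f$ is the averaged Hamiltonian of a perturbed round flow is known; see, e.g., \cite{Sin}. Theorem \ref{first} says that the resulting first-order condition is the only obstruction to integrability. Taking $P=\cR f$ and $\Phi(t)=t$, we get a counterpart of Guillemin's theorem on Zoll deformations \cite{Gui}.

\begin{cor}\label{cor}
Let $k$ be even. For every $f\in\cP_k$ outside a proper algebraic subset, there is an analytic family of metrics $(1+2\varepsilon f(x))\,g_0+O(\varepsilon^2)$ on $\bbR P^2$, each having a first integral of degree $k$ independent of the energy. As $k$ varies, these functions $f$ are dense in $C^\infty(\bbR P^2)$.
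\end{cor}

The dual Moser metric $(\sum x_i^2/a_i)^{-1}g_0$, with $1/a_i=1-2\varepsilon b_i$, is such a family for $f=\sum b_ix_i^2$.

\subsection{Plan of the article}

Section \ref{Round} collects what we need about the complexified round flow. In Section \ref{Linear} we solve a linear matching problem, and we find all its solutions. Section \ref{Construction} turns these solutions into metrics. Section \ref{Completeness} shows that no integrable pair has been missed. Section \ref{Conclusion} states the limits of the result and some open questions.

\section{The complexified geodesic flow of the round sphere}\label{Round}

\subsection{Frames, modes and symmetries}\label{Frames}

The unit tangent bundle of $S^2$ is the group $K=\mathrm{SO}(3)$ of frames $e=(x,v,\xi)$, where $\xi=x\times v$. On $K_\bbC=\mathrm{SO}(3,\bbC)$ we have the left-invariant vector fields
\[
X(x,v,\xi)=(v,-x,0),\qquad N(x,v,\xi)=(\xi,0,-x),\qquad V(x,v,\xi)=(0,\xi,-v).
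\]
The dual forms are $\alpha=v\cdot dx$, $\beta=\xi\cdot dx$ and $\gamma=\xi\cdot dv$, and we put $\Omega=d\alpha=\gamma\wedge\beta$. The field $X$ generates the geodesic flow, and its invariants are the functions of $\xi\in\cQ$.

Let $R_\zeta=\exp(\varphi V)$, with $\zeta=e^{i\varphi}\in\bbC^*$, act on the right. An object has \emph{mode} $m$ if $R_\zeta$ pulls it back to $\zeta^m$ times itself. As in \cite{GK},
\[
X=X_++X_-,\qquad N=i(X_+-X_-),
\]
where $X_\pm$ shifts modes by $\pm1$. We write $u_{\leq0}$ for the sum of the modes $\leq0$ of $u$.

We shall use the compact sets
\[
K_r=KR_r,\qquad A[r_1,r_2]=\bigcup_{r_1\leq r\leq r_2}K_r,\qquad
B_r=\xi(A[r,1])=\big\{\xi\in\cQ\;\big|\;|\xi|^2\leq\tfrac12(r^2+r^{-2})\big\}.
\]

Adding the points $\zeta=0,\infty$ to the fibres of $e\mapsto x$ turns $K_\bbC$ into a $\bbC P^1$-bundle, with local coordinates $(x,\zeta)$. Let $D_r$ be the compact set where $x$ is real and $|\zeta|\leq r$. A function, form or vector field has \emph{order} $\leq m$ if, after multiplication by $\zeta^m$, its coefficients in the frames $(dx,d\zeta/\zeta)$ and $(\partial_x,\zeta\partial_\zeta)$ are holomorphic at $\zeta=0$. Order is preserved by $d$, and by biholomorphisms preserving the divisor $\zeta=0$. For instance $\alpha$, $V$, $X_+$, $X_-$ have orders $\leq1,0,-1,1$ respectively. A function holomorphic near $K_r$, with modes $\geq-m$, extends near $D_r$ with order $\leq m$.

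\medskip\noindent\textbf{Estimates.} ``Near $Z$'' will mean ``holomorphic on a neighbourhood of the compact set $Z$''. A linear operator from objects near $Z$ to objects near $Z'$ is \emph{bounded} if, for each neighbourhood of $Z$, there is a neighbourhood of $Z'$ such that it is bounded for the two sup norms. Near $D_r$, norms are taken after multiplication by the appropriate power of $\zeta$. An object is \emph{small} if it lives on a neighbourhood depending only on those prescribed in Theorem \ref{main}, and tends to $0$ there with the data.

\medskip\noindent\textbf{Symmetries.} Put
\[
\iota(x,v,\xi)=(x,-v,-\xi),\qquad\sigma(x,v,\xi)=(-x,-v,\xi),\qquad\tau(e)=\sigma(\bar e).
\]
The map $\iota=R_{-1}$ is time reversal. The antipodal map $\sigma=\exp(\pi X)$ exchanges $K_r$ and $K_{1/r}$, and reverses modes. The antiholomorphic map $\tau$ acts on functions by $u\mapsto\overline{u\circ\tau}$, and preserves $K_r$ and the modes.

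An object is \emph{symmetric} if it transforms as its round model does. That is, maps commute with $\iota,\sigma,\tau$; first integrals are invariant under $\sigma,\tau$ and have parity $(-1)^k$ under $\iota$; and $1$-forms and their primitives are invariant under $\sigma,\tau$ and odd under $\iota$. Near $K_r$ or $D_r$, with $r<1$, only $\iota$ and $\tau$ are required. For real values of the parameters, all formul\ae\ below respect these symmetries. Whenever a linear choice is made, we average it over them.

\medskip\noindent\textbf{Metrics.} The real $1$-forms on $K$ which kill $V$, and have only the modes $\pm1$, are the forms
\begin{equation}\label{Liouville}
\vt_g=(Mv)\cdot dx,
\end{equation}
with $M$ a field of endomorphisms of $TS^2$. If $M$ is close to the identity, then $(x,v)\mapsto(x,Mv)$ identifies $K$ with the unit cotangent bundle of a metric $g$, and $\vt_g$ with its Liouville form. Every metric close to $g_0$ is obtained in this way. The Reeb field $X_g$ of $\vt_g$ has only the modes $\pm1$. A homogeneous polynomial of degree $k$ in the momenta becomes a real function $F$ with modes $-k,-k+2,\dots,k$. It is a first integral if and only if
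\begin{equation}\label{main-eq}
dF\wedge d\vt_g=0.
\end{equation}

\subsection{The transport equation}

By the Peter--Weyl theorem, a function near $K_r$ is a sum $u=\sum u_{j,m}$, with $|m|\leq j$, of matrix coefficients of spin $j$ and mode $m$. The usual characterization of analytic functions on a compact group, applied to $u\circ R_r$, says that holomorphy near $K_r$ amounts to an estimate
\begin{equation}\label{PW}
\|u_{j,m}\|_{L^2(K)}\leq Ce^{-\delta j}r^{-m}.
\end{equation}
Families bounded on a fixed neighbourhood correspond to fixed $C$ and $\delta$. If $u$ is holomorphic near $A[r_1,r_2]$, its components do not depend on the radius. We call the $u_{j,-j}$ the \emph{bottom components} of $u$.

\begin{lem}\label{transport}
Let $0<r\leq1$. There are bounded operators $\pi$ and $\cJ$ on functions near $K_r$, acting on each spin by formul\ae\ independent of $r$, with the following properties.

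(a) $\pi u$ is the unique $X$-invariant function with the same bottom components as $u$. It is a function of $\xi$ near $B_r$.

(b) $\cJ u$ has zero bottom components, and $(X\cJ u)_{j,m}=u_{j,m}$ for $m<j$. Moreover $u-\pi u=\cJ Xu$.

(c) If $u$ has modes $\geq-n$, then $\cJ u$ has modes $\geq1-n$.
\end{lem}

\begin{proof}
Fix $j$. For $-j\leq m<j$, the operator $X_+$ from mode $m$ to mode $m+1$, and the operator $X_-$ in the opposite direction, are unitary up to the factor
\[
c_m=\tfrac12\sqrt{(j-m)(j+m+1)}\geq\tfrac12 .
\]
Define $w=\cJ u$ by $w_{-j-1}=w_{-j}=0$ and
\begin{equation}\label{recursion}
w_{m+1}=X_-^{-1}(u_m-X_+w_{m-1}),\qquad -j\leq m<j.
\end{equation}
The ratios $c_{m-1}/c_m$ are at most $1$ for $m\leq0$. For $m\geq1$ they are at least $1$, and their product is $c_0/c_{j-1}\leq j+1$. Hence
\[
\|w_{m+1}\|\leq2(j+1)\sum_{m'\leq m}\|u_{m'}\|.
\]
Since $r\leq1$, estimate (\ref{PW}) passes from $u$ to $w$, with $\delta$ replaced by $\delta/2$. Property (c) is read off from (\ref{recursion}). So is the fact that a function $w$ with zero bottom components equals $\cJ Xw$.

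In particular, an $X$-invariant function of spin $j$ is determined by its bottom component. These functions are the harmonic polynomials of degree $j$ in $\xi$. They form a space of dimension $2j+1$, so every bottom component occurs. This defines $\pi$, and completes (b).

The homogeneous recursion shows that the components of an invariant function with $m\leq0$ are no larger than the bottom one. Invariance under $\sigma$ gives the same for $m\geq0$. Thus $\|(\pi u)_{j,m}\|\leq Ce^{-\delta j}r^j$. The series of harmonic polynomials therefore converges near $A[r,1/r]$, that is, near $B_r$.
\end{proof}

\subsection{Forms closed along the level sets}

For a function $E$ of $\xi$, put $Y_E=(NE)V-(VE)N$. Then
\[
i_{Y_E}\Omega=dE,\qquad\alpha(Y_E)=0,\qquad[X,Y_E]=0,
\]
and $X,Y_E$ span the tangent planes to the regular level sets of $E$. If $\eta$ is a $1$-form, and $(h,G)=(\eta(X),\eta(Y_E))$, then
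\begin{equation}\label{closed}
dE\wedge d\eta=(XG-Y_Eh)\,\alpha\wedge\Omega.
\end{equation}

We shall have to move the critical values of $P$. By (G2), the critical set $\Sigma\subset\cQ$ of $P$ is finite. By Hermite interpolation, we can choose a finite-dimensional space $\cS$ of real polynomials of parity $(-1)^k$ such that
\begin{itemize}
\item $ds=0$ on $\Sigma$, for all $s\in\cS$;
\item restriction to $\Sigma$ is an isomorphism from $\cS$ onto the space of functions $u$ on $\Sigma$ with $u(-\xi)=(-1)^ku(\xi)$ and $u(\bar\xi)=\overline{u(\xi)}$.
\end{itemize}
For small $s$ in $\cS$, or in its complexification, we write
\[
P_s=P+s,\qquad Y_s=Y_{P_s}.
\]
Let $d_s$ be the degree of $P_s$, so that $d_0=k$.

A couple $(h,G)$ with $XG=Y_sh$ will be called an \emph{$s$-cocycle}. We put $\delta_sW=(XW,Y_sW)$. This is the complex attached to an integrable system in \cite{GvS}. By (\ref{closed}), each form $\eta$ with $dP_s\wedge d\eta=0$ has an $s$-cocycle. The cocycle of $\alpha$ is $(1,0)$, and that of $dW$ is $\delta_sW$.

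\begin{lem}\label{splitting}
Let $c=(h,G)$ be an $s$-cocycle near $K_r$, with $r\leq1$. Put $W=(\cJ h)_{\leq0}$ and $\pi_sc=\pi(G-Y_sW)$. Then
\begin{equation}\label{split}
c=(0,\pi_sc)+\nu_sc+\delta_sW,
\end{equation}
where $\nu_sc$ is an $s$-cocycle whose two entries have modes $\geq0$ and $\geq-d_s$, respectively. All terms are bounded linear functions of $c$, holomorphic in $s$.
\end{lem}

\begin{proof}
By Lemma \ref{transport}(b), $h'=h-XW$ has modes $\geq0$. The function $G'=G-Y_sW$ satisfies $XG'=Y_sh'$, which has modes $\geq-d_s-1$. Hence $G'-\pi G'=\cJ Y_sh'$ has modes $\geq-d_s$.
\end{proof}

We now fix the radius $r$ once and for all. The lowest mode of $P$ is $P(n)$, where $n=\frac12(\xi-iv)$ is isotropic. Set
\[
a=V(P(n))=-ikP(n),\qquad b=X_+(P(n))=\tfrac i2\,x\cdot\nabla P(n).
\]
The tangent plane to the isotropic cone at $n$ is spanned by $n$ and $x$. So (G1) says that $a$ and $b$ have no common zero on $K$.

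Let $\bar a,\bar b$ be the holomorphic extensions of their complex conjugates; they have modes $k$ and $k-1$. The function $\Delta=\bar a\,VP+\bar b\,X_+P$ has modes $\geq0$, and its mode $0$ is $|a|^2+|b|^2>0$. Choose $r<1$ such that $\Delta$ has no zero on $D_r$, and write
\[
D=D_r,\qquad A=A[r,1/r],\qquad A'=A[r/2,r].
\]
Near $D$, define
\[
U_+=\frac{\bar aV+\bar bX_+}{\Delta},\qquad U=U_+-\alpha(U_+)X,\qquad\theta=-i_U\Omega=-i_{U_+}\Omega.
\]
Then $U_+$ has order $\leq-k$, and $\theta$ has order $\leq1-k$. Moreover,
\[
U_+P=UP=1,\qquad\alpha(U)=0,\qquad\theta(X)=0,\qquad\theta(Y_0)=1.
\]
In particular, $\Sigma$ lies in the interior of $B_r$.

Near $A'$, the cocycle $(h,G)$ is represented by the form $h\alpha+G\theta/\theta(Y_s)$, uniquely up to multiples of $dP_s$. Let $\psi_s$ be the time-one map of the field $-sU/U(P+us)$, where $u\in[0,1]$ is the time. It is defined near $A'$, and
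\begin{equation}\label{psi}
P_s\circ\psi_s=P,\qquad\psi_s^*\alpha=\alpha+s\,\theta+O(s^2).
\end{equation}
Pull-back by $\psi_s$ takes $s$-cocycles to $0$-cocycles, and $\psi_s^*\delta_sW=\delta_0(W\circ\psi_s)$.

\begin{defi}
A $0$-cocycle $(h,G)$ near $K_r$ is \emph{inner} if $h$ has modes $\geq0$ and $G$ has modes $\geq-k$.
\end{defi}

\begin{lem}\label{inner}
An inner cocycle is the cocycle of a form of order $\leq1$ near $D$. Conversely, let $\eta$ have order $\leq1$ near $D$, and satisfy $dP\wedge d\eta=0$. Then $\eta-dW$ has an inner cocycle, for a function $W$ of order $\leq1$ which depends boundedly on $\eta$.
\end{lem}

\begin{proof}
For the first claim, take $h\alpha+G\theta$. For the second, $h=\eta(X)$ has modes $\geq-2$, so $W=(\cJ h)_{\leq0}$ has order $\leq1$. The form $\eta-dW$ has order $\leq1$, and its value on $X$ has order $\leq0$. Now
\[
Y_0=i(VP)X+2i\big[(X_+P)V-(VP)X_+\big],
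\]
and the bracket has order $\leq k-1$. So the value of $\eta-dW$ on $Y_0$ has order $\leq k$.
\end{proof}

\subsection{Division, and Moser's argument}

Let $\Gamma=\xi^{-1}(\Sigma)$. It is a union of complex orbits of $X$, and near $A$ it is the critical locus of $P_s$ for all small $s$. Over a real point of $\Sigma$, the set $\Gamma\cap A$ is a circle. Over a non-real point, it consists of two points exchanged by $\sigma$. Hence a $\sigma$-invariant function, locally constant on $\Gamma$, defines a function on $\Sigma$.

\begin{lem}\label{Cartan}
Near $A$, each of the following can be done by a bounded linear operator, holomorphic in $s$.

(a) Extend a function given on $\Gamma$.

(b) Write a function vanishing on $\Gamma$ as a combination of $VP_s$ and $NP_s$; and write a function vanishing to second order on $\Gamma$ as a combination of their products.

(c) Write a $1$-form which kills $X$ and $Y_s$ as $\mu\,dP_s$.
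\end{lem}

\begin{proof}
The sets $\{|\mathrm{Im}\,x|^2<\delta,\ |\xi|^2<\frac12(r^2+r^{-2})+\delta\}$ form a basis of Stein neighbourhoods of $A$. By (G2), the functions $VP$ and $NP$ generate the ideal of the smooth curve $\Gamma$. For $s=0$, Cartan's Theorem B \cite{Hor} therefore solves (a) and (b). The solution of least $L^2$ norm on a slightly smaller neighbourhood is linear, and it is bounded by the closed graph theorem. As $ds$ vanishes on $\Gamma$, the couple $(VP_s,NP_s)$ is obtained from $(VP,NP)$ by a matrix $1+O(s)$. This settles (b) for all small $s$.

In (c), $\mu$ is defined off $\Gamma$, which has codimension $2$. It extends by Hartogs' theorem, with bounds given by the maximum principle.
\end{proof}

The next lemma is the path method of Moser \cite{Mos}.

\begin{lem}\label{Moser}
Let $\vt_0,\vt_1$ be close to $\alpha$, with $dE\wedge d\vt_i=0$ and $\vt_1-\vt_0=dW+\mu\,dE$, where $\mu$ is small. Assume that we are in one of the following situations:

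(a) near $A$ or near $K_r$, with $E=P_s$;

(b) near $D$, with $E=P$, the forms $\vt_i$ being of order $\leq1$, and $\mu$ of order $\leq1-k$.

Then there is a map close to the identity which preserves $E$ and pulls $d\vt_1$ back to $d\vt_0$. In case (b), it preserves the divisor $\zeta=0$.
\end{lem}

\begin{proof}
Let $\Omega_u=d\vt_0+u\,d\mu\wedge dE$. Put $Z=N$ in case (a), and $Z=X_+$ in case (b). The function $\Omega_u(V,Z)$ is close to a nonzero constant. Since $dE\wedge\Omega_u=0$, the field
\[
Y^u=\frac{(ZE)V-(VE)Z}{\Omega_u(V,Z)}
\]
satisfies $i_{Y^u}\Omega_u=dE$ and $Y^uE=0$. The time-one map of $-\mu Y^u$ has the required properties. In case (b) this field has order $\leq0$, so it is holomorphic and tangent to the divisor.
\end{proof}

\section{A linear matching problem}\label{Linear}

Let $c$ be a $0$-cocycle near $A'$. We look for a function $Q$ of $\xi$ near $B_r$, an inner cocycle $\eta$, and a function $W$ near $K_r$, such that
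\begin{equation}\label{match}
\psi_s^*(0,Q)+c=\eta+\delta_0W\qquad\text{near }K_r.
\end{equation}
For $s=0$ this is Lemma \ref{splitting}. For $s\neq0$ one cannot simply iterate, since composition with $\psi_s$ shrinks the domain. As in the classical Riemann--Hilbert problem with a shift \cite{Gak}, we use both $\psi_s$ and $\psi_s^{-1}$, so that the error extends to a larger domain.

Let $\cB$ be the Banach space of bounded holomorphic functions on the interior of $B_{r/2}$. By Lemma \ref{transport}, $\pi$ maps functions near $A'$ boundedly into $\cB$.

\subsection{Existence of solutions}

\begin{pro}\label{existence}
For small $s$, Equation (\ref{match}) has a solution $(Q,\eta,W)=\Lambda_s(c)$, where $\Lambda_s$ is a bounded linear operator, holomorphic in $s$. For $s=0$ it gives $Q=-\pi_0c$ and $\eta=\nu_0c$.
\end{pro}

\begin{proof}
Let $Q_1\in\cB$. Split the $s$-cocycle $(\psi_s^{-1})^*(0,Q_1)$ near $K_r$, by Lemma \ref{splitting}:
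\[
(\psi_s^{-1})^*(0,Q_1)=(0,Q)+c'+\delta_sW_1.
\]
The modes of $c'$ are bounded below, so $c'$ extends near $A'$. Hence $\psi_s^*c'$ is a $0$-cocycle near $A'$, and
\[
T_sQ_1=\pi_0\psi_s^*c'
\]
defines an operator $T_s:\cB\to\cB$. It is uniformly bounded and holomorphic in $s$. It vanishes at $s=0$, because $c'$ does. By the Schwarz lemma, $\|T_s\|=O(|s|)$.

Applying $\psi_s^*$, and then splitting $\psi_s^*c'$, we obtain
\[
\psi_s^*(0,Q)=(0,Q_1-T_sQ_1)-\nu_0\psi_s^*c'+\delta_0W_2
\]
for some function $W_2$. Now choose $Q_1=-(1-T_s)^{-1}\pi_0c$, and add the splitting of $c$. This gives (\ref{match}), with $\eta=\nu_0c-\nu_0\psi_s^*c'$.
\end{proof}

\subsection{The homogeneous problem}

For $c=0$, Equation (\ref{match}) has the \emph{trivial} solutions
\begin{equation}\label{trivial}
(Y_sw,\;0,\;w\circ\psi_s)\qquad\text{and}\qquad(0,\;\delta_0W',\;-W').
\end{equation}
Here $w$ is a function of $\xi$ near $B_r$, and $W'$ has modes $\geq1$.

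There are other solutions. For $q\in\cP_k$ the cocycle $(0,q)$ is inner, so
\[
\kappa_s(q)=\Lambda_s\big(-(0,q)\big)+\big(0,(0,q),0\big)
\]
solves the homogeneous equation. For $s=0$ it equals $(q,(0,q),0)$.

\begin{pro}\label{uniqueness}
Let neighbourhoods of $B_r$ and $K_r$ be given, and let $s\in\cS$ be small enough. Then every bounded symmetric solution of (\ref{match}) with $c=0$, defined on these neighbourhoods, is the sum of some $\kappa_s(q)$ and of two trivial solutions. The quantities $q$, $w$, $W'$ depend boundedly on the solution.
\end{pro}

\begin{proof}
We alternate two operations on a solution $(Q,\eta,W)$.

\emph{First operation.} Subtract the trivial solution with $w=\pi(W\circ\psi_s^{-1})$. This does not change $\eta$, and afterwards $\widetilde W=W\circ\psi_s^{-1}$ has zero bottom components. Write $(\psi_s^{-1})^*\eta=(h,G)$. This cocycle is defined near $A'$, because $\eta$ is inner. The equation reads $(0,Q)=(h,G)+\delta_s\widetilde W$, so by Lemma \ref{transport}(b),
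\[
\widetilde W=-\cJ h,\qquad Q=G+Y_s\widetilde W.
\]
Thus $Q$ extends near $A'$, and so belongs to $\cB$. Moreover, the new solution is a bounded linear function of $\eta$ alone, with $Q$ measured in $\cB$.

\emph{Second operation.} Suppose $Q\in\cB$. Write $W=\pi W+W_-+W_+$, where $W_-=(W-\pi W)_{\leq0}$. Subtracting a trivial solution of the second kind, we may assume $W_+=0$. Put $c_1=\psi_s^*(0,Q)$ and $\eta=(h_1,G_1)$. Then
\[
c_1=(h_1,\;G_1+Y_0\pi W)+\delta_0W_-.
\]
As $h_1$ has modes $\geq0$, the recursion (\ref{recursion}) shows that $W_-$ is the function which Lemma \ref{splitting} attaches to $c_1$. As $Y_0\pi W$ is $X$-invariant, it follows that
\[
\eta=\nu_0c_1+(0,q),\qquad q=\pi G_1.
\]
The function $G_1$ has no bottom component with $j>k$. So $q$ is a polynomial of degree $\leq k$, and by symmetry $q\in\cP_k$.

Now subtract $\kappa_s(q)$. The new inner cocycle is a bounded linear function of $(Q,q)\in\cB\times\cP_k$. This function is holomorphic in $s$, and vanishes at $s=0$. Hence the new inner cocycle is $O(|s|)(\|Q\|_\cB+|q|)$ on a neighbourhood $\mathcal N$ of $K_r$ that does not depend on the solution.

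\emph{Iteration.} After one application of both operations, $\eta$ is bounded on $\mathcal N$. Each further application multiplies the norm of $\eta$ on $\mathcal N$ by $O(|s|)$. At every stage, the remaining solution and the terms subtracted are bounded, on fixed neighbourhoods, by a constant times the norm of the current or the preceding $\eta$. For small $s$, the subtracted terms therefore form convergent series, and the remainder tends to $0$.
\end{proof}

\section{Construction of the integrable pairs}\label{Construction}

\subsection{The action function as a cocycle}

\begin{lem}\label{reduction}
Let $h$ be a function near $K$, or near $A$, which is invariant under $\iota$ and $\sigma$. Put $W=(\cJ h)_{\leq0}$ and $\widehat W=W+\sigma^*W$. Then $f=h-X\widehat W$ is an even function of $x$ alone, and $\cR f$ is the mean of $h$ along the orbits of $X$.
\end{lem}

\begin{proof}
By parity, $W$ has modes $\leq-1$; in particular it extends to all larger radii. The function $XW$ has modes $\leq0$, and the same negative modes as $h$. Likewise $X\sigma^*W$ has modes $\geq0$, and the same positive modes as $h$. So $f$ has mode $0$, and it is $\sigma$-invariant. Finally, $X\widehat W$ has mean zero.
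\end{proof}

\begin{lem}\label{functions}
Let $u$ be a real, even function near $S^2\subset\cQ$, with $Y_su=0$, where $s\in\cS$ is small. Then $u=\Phi(P_s)$, for an admissible $\Phi$ near $I$ which depends boundedly on $u$.
\end{lem}

\begin{proof}
By the holomorphic Morse lemma, each point of $S^2$ has a complex neighbourhood, of uniform size, in which the level sets of $P_s$ are connected. There, $u$ is a holomorphic function of $P_s$. The resulting germs define a continuous map from $S^2$ to the sheaf of analytic germs on $\bbR$. A connected component of this sheaf is a Hausdorff $1$-manifold, mapped to $\bbR$ by a local homeomorphism, hence injectively. So the germs belong to a single function $\Phi$. It is admissible, because $u$ is real and even.
\end{proof}

Let $\Phi$ be admissible. Then $(\Phi(P_s),0)$ is an $s$-cocycle near $K$. Subtracting $\delta_s\widehat W$ as in Lemma \ref{reduction}, we obtain a cocycle $(f,G')$ with
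\begin{equation}\label{Funk}
\cR f=\Phi(P_s).
\end{equation}
Put $G_\Phi=G'-\pi G'$. By Lemma \ref{splitting} it has modes $\geq-d_s$, and it is $\sigma$-invariant. So it has only finitely many modes. The cocycle $(f,G_\Phi)$ is therefore defined near $A[r/2,2/r]$. It is bounded and linear in $\Phi$, and holomorphic in $s$.

\subsection{Adjusting the critical values}\label{Adjust}

Given $(s,q,\Phi)$, let
\begin{equation}\label{data}
c=\psi_s^*(1+f,G_\Phi)-(1,0),\qquad(Q,\eta,W)=\Lambda_s(c)+\kappa_s(q),\qquad G=G_\Phi+Q.
\end{equation}
Equation (\ref{match}) then says that
\begin{equation}\label{match2}
\psi_s^*(1+f,G)=(1,0)+\eta+\delta_0W.
\end{equation}

We want $(1+f,G)$ to come from a $1$-form near $A$. This requires $G$ to vanish on $\Gamma$, where $Y_s$ does. Now $XG=Y_sf$ vanishes on $\Gamma$, so $G$ defines a function $G|_\Sigma$. It is holomorphic in $s$, and affine in $(q,\Phi)$. For $(q,\Phi)=0$, Equation (\ref{psi}) and Proposition \ref{existence} give $G=-s+O(s^2)$. By the choice of $\cS$ and the implicit function theorem, the equation
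\begin{equation}\label{critical}
G|_\Sigma=0
\end{equation}
has a unique small solution $s=s(q,\Phi)$. It is real, by symmetry. We take this value of $s$ from now on.

By Lemma \ref{Cartan}(b), there is a small combination $\lambda$ of $\beta$ and $\gamma$, near $A$, with $\lambda(Y_s)=G$. Writing $\eta=(h_1,G_1)$, we put
\begin{equation}\label{forms}
\vt=(1+f)\alpha+\lambda\quad\text{near }A,\qquad\vt_+=(1+h_1)\alpha+G_1\theta\quad\text{near }D.
\end{equation}
These forms satisfy $dP_s\wedge d\vt=0$ and $dP\wedge d\vt_+=0$, and $\vt_+$ has order $\leq1$. By (\ref{match2}), we have $\psi_s^*\vt-\vt_+=dW+\mu\,dP$ near $K_r$, with $\mu$ small. Composing $\psi_s$ with the map of Lemma \ref{Moser}, we obtain a symmetric map $\Psi$ near $K_r$, close to the identity, such that
\begin{equation}\label{gluing}
\Psi^*d\vt=d\vt_+,\qquad P_s\circ\Psi=P.
\end{equation}

\subsection{Recovering the metric}

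Gluing by $\Psi$ and $\sigma\Psi\sigma$ deforms our $\bbC P^1$-bundle. The next proposition shows that the fibres survive. It is a nonlinear Birkhoff factorization, and plays the part of the discs in \cite{LM}.

\begin{pro}\label{Birkhoff}
Let $\Psi$ be a symmetric map near $K_r$, close to the identity. There are symmetric maps $\chi$ near $A$ and $\chi_+$ near $D$, close to the identity, such that $\chi_+$ preserves the divisor $\zeta=0$, and $\chi=\Psi\circ\chi_+$ near $K_r$.
\end{pro}

\begin{proof}
Choose $r'<r<r''$ close to $r$. Let $e$ lie in a small complex neighbourhood of $K$. We look for bounded holomorphic functions $w_0,w_1,w_\infty$ of $\zeta$, with values in $\mathfrak{so}(3,\bbC)$, on the domains
\[
|\zeta|<r'',\qquad r'<|\zeta|<1/r',\qquad|\zeta|>1/r''
\]
respectively. We require that $w_1$ have no constant Laurent coefficient, and that, on the two overlaps,
\[
e\exp(w_1)R_\zeta=\Psi\big(e\exp(w_0)R_\zeta\big),\qquad
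e\exp(w_1)R_\zeta=\sigma\Psi\sigma\big(e\exp(w_\infty)R_\zeta\big).
\]
These equations express $w_1-w_0$ and $w_1-w_\infty$ as small functions of $w_0$ and $w_\infty$, with small Lipschitz constants. By the Laurent decomposition, the map
\[
(w_0,w_1,w_\infty)\mapsto(w_1-w_0,\;w_1-w_\infty)
\]
is an isomorphism of Banach spaces. The contraction principle gives a unique small solution, holomorphic in $e$.

By uniqueness, replacing $e$ by $eR_{\zeta_0}$, with $|\zeta_0|=1$, only reparametrizes the three curves by $\zeta\mapsto\zeta_0\zeta$. The same holds for $\zeta_0$ near the unit circle, by analytic continuation. Hence
\[
\chi(eR_\zeta)=e\exp(w_1)R_\zeta,\qquad\chi_+(eR_\zeta)=e\exp(w_0)R_\zeta
\]
are well defined. The second formula extends to $\zeta=0$, since $w_0$ does. Uniqueness also shows that both maps are symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Apply Proposition \ref{Birkhoff} to the map $\Psi$ of (\ref{gluing}). Being symmetric, $\chi$ preserves $K$. Put
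\[
\omega=\chi^*d\vt,\qquad F=P_s\circ\chi.
\]
These are real on $K$, and $dF\wedge\omega=0$. Near $K_r$ they coincide with $\chi_+^*d\vt_+$ and $P\circ\chi_+$. So they extend across $\zeta=0$, with orders $\leq1$ and $\leq k$. Reality and parity then force $\omega$ to have only the modes $\pm1$, and $F$ only the modes $-k,-k+2,\dots,k$.

In particular $L_V^2\omega=-\omega$. As $\omega$ is closed, it is the differential of $-i_VL_V\omega$. This $1$-form kills $V$, has modes $\pm1$, and is close to $\alpha$. So it is the Liouville form $\vt_g$ of a metric, as in (\ref{Liouville}). By (\ref{main-eq}) and $\sigma$-invariance, $(g,F)$ is an integrable pair. This is $(g_{q,\Phi},F_{q,\Phi})$.

Since $H^1(K,\bbR)=0$, the form $\vt_g-\chi^*\vt$ is exact. The preimage under $\chi$ of an orbit of $X$ lies in a level set $F=t$. By (\ref{Funk}) and (\ref{forms}), its action is $2\pi(1+\Phi(t))$.
\end{proof}

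\subsection{The first variation}

\begin{proof}[Proof of Theorem \ref{first}]
Every step of the construction is holomorphic in $\varepsilon$. Write $\dot g$ for the derivative of the metric at $\varepsilon=0$. By (\ref{Liouville}), $\dot\vt_g(X)=\frac12\dot g(v,v)$.

Differentiate the relation $\vt_g=\chi^*\vt+\text{exact}$, evaluate on $X$, and average along the orbits of $X$. The Lie derivative of $\alpha$, the exact term and $\lambda$ contribute nothing. So $h=\frac12\dot g(v,v)$ has mean $\Phi(P)$.

By Lemma \ref{reduction}, $h=f+X\widehat W$, with $\cR f=\Phi(P)$. Since $h$ has modes $0,\pm2$, the function $\widehat W$ has modes $\pm1$. Thus $\widehat W=Z\cdot v$, for an analytic vector field $Z$ on $\bbR P^2$, and $\dot g=2fg_0+L_Zg_0$. The flow of $Z$ removes the last term.

Conversely, linearize (\ref{main-eq}) with $\dot\vt_g=f\alpha$. By (\ref{closed}), the result is $X\dot F=Y_0f$. Averaging along $X$ gives $Y_0\cR f=0$, and Lemma \ref{functions} applies.
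\end{proof}

Corollary \ref{cor} follows, because $\cR$ is a linear automorphism of $\cP_k$ when $k$ is even.

\section{Completeness of the family}\label{Completeness}

We now prove Theorem \ref{main}(ii). Let $(g,F)$ be an integrable pair close to $(g_0,P)$. As $\vt_g$ and $F$ have finitely many modes, they are close to $\alpha$ and $P$ both near $A$ and near $D$.

\subsection{A normal form for the first integral}

\begin{pro}\label{normal}
There are a small $s\in\cS$, and symmetric maps $\phi$ near $A$ and $\phi_+$ near $D$, close to the identity, such that
\[
F\circ\phi=P_s,\qquad F\circ\phi_+=P.
\]
The map $\phi_+$ preserves the divisor $\zeta=0$.
\end{pro}

\begin{proof}
Put $F_u=P+u(F-P)$. The field $-(F-P)U_+/(U_+F_u)$ is small, and has order $\leq0$. Its time-one map is $\phi_+$.

Near $A$, we follow the proof of Tougeron's implicit function theorem \cite{Tou}. For $z\in\bbC^2$, write $e\cdot z=e\exp(z_1V+z_2N)$.

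Let $e\in\Gamma$. By (G2), the function $z\mapsto F(e\cdot z)$ has a unique small critical point $z^0(e)$. The point $e\cdot z^0(e)$ is then critical for $F$, because $F$ is invariant under $X_g$, which is transverse to the surface $z\mapsto e\cdot z$. The value of $F$ at this point is locally constant on $\Gamma$, and symmetric. It therefore equals $P_s(e)$, for a unique small $s\in\cS$.

Extend $z^0$ by Lemma \ref{Cartan}(a), and put $\phi_1(e)=e\cdot z^0(e)$. The function $F\circ\phi_1-P_s$ is small, and vanishes to second order on $\Gamma$. Let $y$ be the column $(VP_s,NP_s)$. By Lemma \ref{Cartan}(b),
\[
F\circ\phi_1=P_s+y^TCy
\]
for a small matrix $C$. On the other hand, Taylor's formula with integral remainder gives
\[
P_s(e\cdot z)=P_s(e)+y^Tz+z^TH(e,z)z.
\]
The matrix equation $C'+C'^TH(e,C'y)C'=C$ has a unique small solution $C'$. The map $\phi_2(e)=e\cdot(C'y)$ then satisfies $P_s\circ\phi_2=F\circ\phi_1$. Take $\phi=\phi_1\circ\phi_2^{-1}$.
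\end{proof}

\subsection{Identifying the parameters}

\begin{pro}\label{conjugacy}
There are small $q$ and $\Phi$ with the following property. Let $(g',F')=(g_{q,\Phi},F_{q,\Phi})$. Then there are symmetric maps $\Theta$ near $A$ and $\Theta_+$ near $D$, close to the identity, both of which pull $(d\vt_{g'},F')$ back to $(d\vt_g,F)$. The map $\Theta_+$ preserves the divisor $\zeta=0$.
\end{pro}

\begin{proof}
Put $\widetilde\vt=\phi^*\vt_g$ and $\widetilde\vt_+=\phi_+^*\vt_g$. Then $dP_s\wedge d\widetilde\vt=0$ and $dP\wedge d\widetilde\vt_+=0$, and $\widetilde\vt_+$ has order $\leq1$.

By Lemma \ref{reduction}, after subtracting a small exact form from $\widetilde\vt$, its cocycle becomes $(1+f,\widetilde G)$, where $f$ is an even function of $x$. Averaging $X\widetilde G=Y_sf$ gives $Y_s\cR f=0$. By Lemma \ref{functions}, $\cR f=\Phi(P_s)$ for a small admissible $\Phi$; this fixes the neighbourhood $\cU$. As $\cR$ is injective on even functions, $f$ is the function of (\ref{Funk}). Hence
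\[
\widetilde G=G_\Phi+\widetilde Q,
\]
where $\widetilde Q$ is $X$-invariant, and so is a function of $\xi$ near $B_r$. Note that $\widetilde G$ vanishes on $\Gamma$, being the value of a $1$-form on $Y_s$.

By Lemma \ref{inner}, after subtracting a small exact form of order $\leq1$ from $\widetilde\vt_+$, its cocycle becomes $(1,0)+\widetilde\eta$, with $\widetilde\eta$ inner.

Near $K_r$, the map $\psi_s^{-1}\phi^{-1}\phi_+$ preserves $P$ and is close to the identity. So it has the form $e\mapsto\exp(t_1(e)X+t_2(e)Y_0)(e)$, with small $t_1,t_2$. Scaling $t_1$ and $t_2$ joins it to the identity within the level sets of $P$. By the homotopy formula, it changes any $0$-cocycle by $\delta_0$ of a small function. Consequently,
\[
\psi_s^*(1+f,\;G_\Phi+\widetilde Q)=(1,0)+\widetilde\eta+\delta_0\widetilde W
\]
for a small $\widetilde W$. In other words, $(\widetilde Q,\widetilde\eta,\widetilde W)$ solves (\ref{match}), with $c$ as in (\ref{data}).

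Apply Proposition \ref{uniqueness} to the difference between this solution and $\Lambda_s(c)$. We find a small $q$ such that, in the notation of (\ref{data}),
\begin{equation}\label{compare}
\widetilde G=G+Y_sw,\qquad\widetilde\eta=\eta+\delta_0W',
\end{equation}
where $w$ and $W'$ are small, $w$ is a function of $\xi$, and $W'$ has modes $\geq1$. The first relation shows that $G$ vanishes on $\Gamma$. So $s$ solves (\ref{critical}), and hence $s=s(q,\Phi)$.

Let $\vt$ and $\vt_+$ be the forms (\ref{forms}) attached to $(q,\Phi)$. By (\ref{compare}) and Lemma \ref{Cartan}(c), $\widetilde\vt-\vt$ is the sum of an exact form and of a small multiple of $dP_s$. Likewise, $\widetilde\vt_+-\vt_+$ is the sum of an exact form of order $\leq1$ and of $\mu\,dP$. Evaluation on $U_+$ shows that $\mu$ is small, of order $\leq1-k$.

Lemma \ref{Moser} now provides maps $m$ near $A$ and $m_+$ near $D$, preserving $P_s$ and $P$ respectively, with $m^*d\vt=d\widetilde\vt$ and $m_+^*d\vt_+=d\widetilde\vt_+$. Let $\chi,\chi_+$ be the maps used to construct $(g',F')$. We take
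\[
\Theta=\chi^{-1}m\,\phi^{-1},\qquad\Theta_+=\chi_+^{-1}m_+\phi_+^{-1}.\qedhere
\]
\end{proof}

\subsection{From conjugacy to isometry}

It remains to modify $\Theta$ and $\Theta_+$ so that they agree near $K_r$.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $Y_g$ be the field near $A$ defined by $i_{Y_g}d\vt_g=dF$ and $\vt_g(Y_g)=0$. It commutes with $X_g$. Near $K_r$, these two fields span the tangent planes to the level sets of $F$. The map $\Theta^{-1}\Theta_+$ preserves $F$, so it has the form
\[
e\mapsto\exp\big(t_1(e)X_g+t_2(e)Y_g\big)(e),
\]
with $t_1,t_2$ small. Such a map pulls $d\vt_g$ back to $d\vt_g+dt_2\wedge dF$. Since ours preserves $d\vt_g$, the function $t_2$ is constant along the level sets of $F$.

Thus $t_2\circ\phi$ is killed by $X$ and $Y_s$. By Lemma \ref{transport}(a), it extends to a small function of $\xi$ near $B_r$, still killed by $Y_s$. So $t_2$ extends near $A$, and the flow of $t_2Y_g$ is symmetric and preserves $(d\vt_g,F)$. We compose $\Theta$ with the time-one map of this flow.

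The points $\Theta(e)$ and $\Theta_+(e)$ now lie on the same complex geodesic of $g'$. That is,
\[
\Theta_+(e)=\exp\big(t(e)X_{g'}\big)\,\Theta(e)\qquad\text{near }K_r,
\]
where $t$ is small, $\tau$-invariant and odd under $\iota$. In particular, $t$ has only odd modes. Put
\[
t'=t_{\leq0}+\sigma^*t_{\leq0},\qquad t''=t'-t.
\]
The function $t'$ is holomorphic near $A$, and real on $K$. The function $t''$ has modes $\geq1$. The two formul\ae
\[
\widehat\Theta(e)=\exp\big(t'(e)X_{g'}\big)\Theta(e),\qquad
\widehat\Theta(e)=\exp\big(t''(e)X_{g'}\big)\Theta_+(e)
\]
agree near $K_r$. The second is holomorphic at $\zeta=0$, because $t''$ has order $\leq-1$, while $X_{g'}$ has order $\leq1$. Together they define a map $\widehat\Theta$ near $D_1$, which is symmetric on $K$. Displacements along $X_{g'}$ preserve $d\vt_{g'}$ and $F'$, so
\[
\widehat\Theta^*d\vt_{g'}=d\vt_g,\qquad F'\circ\widehat\Theta=F.
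\]

On the disc $|\zeta|\leq1$ over a point of $S^2$, the function $x\circ\widehat\Theta$ is holomorphic, and it is real on the boundary. It is therefore constant. So $\widehat\Theta$ maps the fibres of $K\to S^2$ to fibres, and covers a diffeomorphism of $\bbR P^2$.

The form $\widehat\Theta^*\vt_{g'}-\vt_g$ is closed and kills $V$, so it comes from the base. Being odd under $\iota$, it vanishes. Hence $\widehat\Theta$ is the cotangent lift of the diffeomorphism it covers. This diffeomorphism is an isometry from $g$ to $g'$, and it carries $F$ to $F'$.
\end{proof}

\begin{rmk}
The function $\Phi$ is an invariant of the pair, but we do not claim this for $q$, since rotations act. Some finite-dimensional parameter is certainly needed: all the round pairs $(g_0,P+q)$ have $\Phi=0$, and they form, modulo rotations, a family of dimension at least $(k+1)(k+2)/2-3$.
\end{rmk}

\section{Conclusion and outlook}\label{Conclusion}

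Near a generic round system on the projective plane, the analytic geodesic flows with a first integral of degree $k$ form one family, governed by an arbitrary action function and by finitely many constants. For $k=2$ this agrees with the classical description of Liouville surfaces \cite{Kol,BMF}, among which are the ellipsoid and the dual Moser system. The same description thus holds in every degree.

Our result is local in the space of metrics, and it rests on three hypotheses: analyticity, genericity of $P$, and central symmetry. We have not treated the cases where they fail. For smooth metrics, one expects an independent action function on each edge of the Reeb graph of $P$. Without central symmetry, one expects a second free function, accounting for Zoll deformations. Another open question, in the spirit of \cite{DV}, is to decide for which $(q,\Phi)$ the first integral can be quantized as a differential operator commuting with a Laplace-type operator.

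\begin{thebibliography}{99}

\bibitem{BM} M. Bialy, A.E. Mironov, {\it Rich quasi-linear system for integrable geodesic flows on 2-torus}, Discrete Contin. Dyn. Syst. {\bf 29} (2011) 81--90.

\bibitem{BP} J. Bohr, G.P. Paternain, {\it The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. {\bf 10} (2023) 727--769.

\bibitem{BKF} A.V. Bolsinov, V.V. Kozlov, A.T. Fomenko, {\it The Maupertuis principle and geodesic flows on the sphere arising from integrable cases in the dynamics of a rigid body}, Russian Math. Surveys {\bf 50} (1995) 473--501.

\bibitem{BMF} A.V. Bolsinov, V.S. Matveev, A.T. Fomenko, {\it Two-dimensional Riemannian metrics with integrable geodesic flows. Local and global geometry}, Sb. Math. {\bf 189} (1998) 1441--1466.

\bibitem{BMMT} A. Bolsinov, V.S. Matveev, E. Miranda, S. Tabachnikov, {\it Open problems, questions, and challenges in finite-dimensional integrable systems}, Phil. Trans. R. Soc. A {\bf 376} (2018) 20170430; arXiv:1804.03737.

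\bibitem{DM} H.R. Dullin, V.S. Matveev, {\it A new integrable system on the sphere}, Math. Res. Lett. {\bf 11} (2004) 715--722.

\bibitem{DMPS} H.R. Dullin, V.S. Matveev, G.P. Palshin, S. Scapucci, {\it Rotationally symmetric Zoll metrics with a cubic integral}, arXiv:2609.31481.

\bibitem{DV} C. Duval, G. Valent, {\it A new integrable system on the sphere and conformally equivariant quantization}, J. Geom. Phys. {\bf 61} (2011) 1329--1347.

\bibitem{Gak} F.D. Gakhov, {\sl Boundary Value Problems}, Pergamon Press (1966).

\bibitem{GvS} M.D. Garay, D. van Straten, {\it Classical and quantum integrability}, Mosc. Math. J. {\bf 10} (2010) 519--545.

\bibitem{Gui} V. Guillemin, {\it The Radon transform on Zoll surfaces}, Adv. Math. {\bf 22} (1976) 85--119.

\bibitem{GK} V. Guillemin, D. Kazhdan, {\it Some inverse spectral results for negatively curved 2-manifolds}, Topology {\bf 19} (1980) 301--312.

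\bibitem{Hor} L. H\"ormander, {\sl An Introduction to Complex Analysis in Several Variables}, 3rd edition, North-Holland (1990).

\bibitem{Kiy} K. Kiyohara, {\it Two-dimensional geodesic flows having first integrals of higher degree}, Math. Ann. {\bf 320} (2001) 487--505.

\bibitem{Kol} V.N. Kolokoltsov, {\it Geodesic flows on two-dimensional manifolds with an additional first integral that is polynomial in the velocities}, Math. USSR-Izv. {\bf 21} (1983) 291--306.

\bibitem{LM} C. LeBrun, L.J. Mason, {\it Zoll manifolds and complex surfaces}, J. Differential Geom. {\bf 61} (2002) 453--535.

\bibitem{MS} V.S. Matveev, V.V. Shevchishin, {\it Two-dimensional superintegrable metrics with one linear and one cubic integral}, J. Geom. Phys. {\bf 61} (2011) 1353--1377.

\bibitem{Mos} J. Moser, {\it On the volume elements on a manifold}, Trans. Amer. Math. Soc. {\bf 120} (1965) 286--294.

\bibitem{PT} M.V. Pavlov, S.P. Tsarev, {\it On local description of two-dimensional geodesic flows with a polynomial first integral}, J. Phys. A {\bf 49} (2016) 175201.

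\bibitem{Sel} E.N. Selivanova, {\it New examples of integrable conservative systems on $S^2$ and the case of Goryachev--Chaplygin}, Comm. Math. Phys. {\bf 207} (1999) 641--663.

\bibitem{Sin} D.O. Sinitsyn, {\it Geodesics on deformed spheres asymptotically described using the Funk transform}, arXiv:1003.5449.

\bibitem{Tou} J.-C. Tougeron, {\sl Id\'eaux de fonctions diff\'erentiables}, Springer (1972).

\bibitem{Val} G. Valent, {\it On a class of integrable systems with a cubic first integral}, Comm. Math. Phys. {\bf 299} (2010) 631--649.

\end{thebibliography}
\end{document}
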